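\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\ta}{\theta}
\newcommand{\si}{\sigma}
\newcommand{\Da}{\Delta}
\newcommand{\ol}{\overline}
\newcommand{\imp}{\operatorname{Imp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[All basic Cremer Julia sets are solar]
{All basic quadratic Cremer Julia sets are solar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that quadratic red dwarf Julia sets do not exist. For every quadratic
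polynomial with a Cremer fixed point, an angle which never maps into the
rotational Cantor set has a degenerate impression, disjoint from all other
impressions, at which the Julia set is connected im kleinen. The excluded set
of angles has Hausdorff dimension zero and cannot be reduced. Using the
star-like structure of the mother hedgehog we deduce that uncountably many rays
land at the Cremer point, which answers a question of McMullen. We also prove
that a quadratic Julia set is locally connected if it has a fixed Siegel disk
bounded by a Jordan curve through the critical point.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Dudko and Lyubich \cite{DL1} have recently gained control of the critical orbit
of the polynomial
\[
P(z)=e^{2\pi i\ta}z+z^2
\]
for every irrational $\ta\in(0,1)$. In this paper we pass from the critical
orbit to the entire Julia set $J$ and describe the impressions of its external
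rays. The fixed point $0$ is denoted by $p$ and the critical point by $c$. If
$P$ is not linearizable at $p$, it is called a \emph{basic Cremer polynomial}.

We recall what is known in the Cremer case. The set $J$ is not locally
connected (Douady and Sullivan, see \cite[\S18]{Mil}), and it has no
non-degenerate locally connected monotone image \cite{BO2}. It may have positive
area \cite{BC}. No ray lands at $c$ \cite{Kiwi}. McMullen asked whether $J$ can
have a \emph{biaccessible} point, that is, a common landing point of two rays.
Schleicher and Zakeri \cite{SZ} reduced the candidates to $p$ and its
preimages. To our knowledge the question has remained open.

An angle is \emph{K-separate} if its impression meets no other impression, and
an impression is \emph{degenerate} if it is a point. The set $J$ is
\emph{connected im kleinen} at $z$ if $z$ has arbitrarily small connected, not
necessarily open, neighborhoods in $J$. Blokh and Oversteegen found the
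following dichotomy.

\begin{theorem}[\cite{BO1}]\label{old}
The Julia set of a basic Cremer polynomial is of one of two types.
\begin{description}
\item[Solar] Every angle with a dense orbit is K-separate and has a degenerate
impression, at which $J$ is connected im kleinen.
\item[Red dwarf] All impressions are non-degenerate and contain $p$, and $J$ is
nowhere connected im kleinen.
\end{description}
\end{theorem}

Blokh, Buff, Ch\'eritat and Oversteegen \cite{BBCO} constructed solar Julia sets
of positive area. Their rotation numbers are of high type (all partial quotients
are large) and lie close to a number of bounded type. They asked whether red
dwarf Julia sets exist.

Later work has concentrated on the filled postcritical set $H$, called the
\emph{mother hedgehog}. For $\ta$ of high type its topology was determined by
Cheraghi \cite{Che}; see also Shishikura and Yang \cite{SY}. For arbitrary $\ta$,
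Dudko and Lyubich proved that $P|_H$ is a homeomorphism and that $H$ is
star-like \cite{DL1,DL2}, Dudko and Lim bounded the geometry of the pullbacks of
$H$ \cite{DLim}, and Lim proved that $\partial H$ has zero area \cite{Lim}.
Pullbacks of $H$ are also studied in \cite[\S10]{BOT}. They can be arranged in
strings as in \cite{BBCO}, so after \cite{DL1} the bare statement that $J$ is
solar is within reach of earlier methods. That statement, however, says nothing
about the points whose orbits converge to $H$, and these points carry all the
area of $J$. Our aim is to treat all angles.

Let $\si$ be the doubling map of $\R/\Z$, and let $F$ be the $\si$-invariant
rotational Cantor set with rotation number $\ta$ \cite{BS}. Call an angle
\emph{exceptional} if its orbit meets $F$. Exceptional angles form a set of
Hausdorff dimension zero. Put $H_\infty=\bigcup_{n\ge0}P^{-n}(H)$.

\begin{theorem}\label{main}
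Let $\ta$ be any irrational number.
\begin{enumerate}
\item Every non-exceptional angle is K-separate and has a degenerate impression,
at which $J$ is connected im kleinen. These impressions are exactly the points
of $J\setminus H_\infty$.
\item The impression of an exceptional angle is mapped by an iterate of $P$ into
the impression of a single prime end of $\widehat\C\setminus H$.
\end{enumerate}
\end{theorem}

In the Cremer case part (1) is sharp, and part (2) answers McMullen's question.

\begin{theorem}\label{cremer}
The Julia set of every basic Cremer polynomial is solar. Moreover:
\begin{enumerate}
\item An angle is K-separate if and only if it is not exceptional.
\item For all but countably many $t\in F$ the impression of $t$ is either $\{p\}$
or an arc with endpoint $p$. It equals $\{p\}$ on a dense $G_\delta$-subset of
$F$. Hence the biaccessible points of $J$ are exactly $p$ and its preimages.
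\item $J$ is connected im kleinen at $z$ if and only if $z\notin H_\infty$.
\end{enumerate}
\end{theorem}

By \cite{Lim} the set $H_\infty$ has zero area in this case. Thus every basic
Cremer Julia set of positive area is connected im kleinen at Lebesgue almost all
of its points.

In the Siegel case, local connectivity was proved by Petersen \cite{Pet} for
bounded type, and by Petersen and Zakeri \cite{PZ} when the $n$-th partial
quotient is $e^{O(\sqrt n)}$. We obtain the exact criterion.

\begin{corollary}\label{siegel}
The set $J$ is locally connected if and only if $P$ has a Siegel disk bounded by
a Jordan curve containing $c$. For $\ta$ of sufficiently high type this holds if
and only if $\ta$ is a Herman number.
\end{corollary}

We work in the uniformizing coordinate of $\C\setminus H$, an idea due to
P\'erez-Marco \cite{PM}. The main tool is a uniform contraction property of
inverse branches, Lemma~\ref{contr}. It gives a complex bound,
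Lemma~\ref{piece}, which is modeled on the puzzle estimates of Petersen
\cite{Pet} and Yampolsky \cite{Yam} and is related to the butterfly bounds of
Dudko, Lim and Lyubich \cite{DLL}. A combinatorial argument then spreads this
bound to all angles. The star-like structure of $H$ is used only for
Theorem~\ref{cremer}(2) and for the ``only if'' part of
Theorem~\ref{cremer}(3). We do not decide which rays with non-degenerate
impressions land.

\section{Preliminaries}

\subsection{General facts and notation}

The impression of the angle $t$ is denoted by $\imp(t)$. Impressions are
continua, they cover $J$, they depend upper semicontinuously on $t$, and
$P(\imp(t))=\imp(\si(t))$. Let $\psi$ be the involution exchanging the two
preimages of a point under $P$. Constants, including those in the symbols
$\lesssim$ and $\asymp$, may depend on $\ta$.

Let $\rho$ be the hyperbolic metric of the upper half-plane $\HH$, and let
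$N_R(X)$ be the closed $R$-neighborhood of $X$ in this metric. For an interval
$U\subset\R$ let $\Da(U)\subset\HH$ be the open half-disk with diameter $U$. If
$U$ is divided into two intervals $U'$ and $U''$, then
\begin{equation}\label{thin}
\Da(U)\subset N_1(\Da(U')\cup\Da(U'')).
\end{equation}
A univalent map $\chi:\HH\to\HH$ does not expand $\rho$; the hyperbolic norm of
its derivative is written $\|\chi'\|$. We say that $\chi$ is \emph{real on $U$}
if it extends continuously to a homeomorphism of $U$ onto a real interval. Then
$\chi$ extends univalently across $U$ by reflection, so that the Koebe theorems
apply, and $\chi(\Da(U))\subset\Da(\chi(U))$ by the Schwarz lemma.

Let $\delta(k)\in(-1/2,1/2)$ be congruent to $k\ta$ modulo $1$. Let $q_m$,
$m\ge1$, be the denominators of the convergents of $\ta$, and put
$\e_m=\delta(q_m)$ and $d_m=q_m\ta-\e_m\in\Z$. The signs of the $\e_m$ alternate,
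$|\e_m|\ge|\e_{m+1}|+|\e_{m+2}|$, and $|\delta(k)|\ge|\e_m|$ for $0<k<q_{m+1}$.
Any $q_{m+1}$ consecutive points of an orbit of the rotation cut the circle into
arcs shorter than $2|\e_m|$. Any $q_m+q_{m+1}$ consecutive points cut it into
arcs of lengths $|\e_m|$ and $|\e_{m+1}|$.

We write $(a,b)$ for the interval between $a$ and $b$, in either order. Call $k$
a \emph{record} if $\delta(r)\notin(0,\delta(k))$ for $0<r<k$. Up to finitely
many exceptions, the records are the numbers $q_{m-1}+lq_m\le q_{m+1}$ with
$l\ge1$, and the value of $\delta$ at such a number is $\e_{m-1}+l\e_m$.

\subsection{Siegel polynomials and mother hedgehogs}

Put $V=\C\setminus H$ and $H'=\psi(H)$. If $\ta$ is of bounded type, then $H$ is
the closed Siegel disk, $\partial H$ is a Jordan curve through $c$, and
$P|_{\partial H}$ is conjugate to the rotation. An arc of $\partial H$ is of
\emph{level $m$} if the conjugacy gives it length $|\e_m|$. The next theorem
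collects Theorems 1.1 and 1.2 and property (III) in \S1.2 of \cite{DL1}; see also
\cite[\S1.2]{Lim}.

\begin{theorem}[Dudko--Lyubich]\label{dl}
{\rm(a)} Let $\ta$ be of bounded type, let $I\subset\partial H$ be an arc of
level $m$, and let $3I$ be its union with the two adjacent arcs of level $m$. The
extremal width of the family of curves joining $I$ to $\partial H\setminus3I$ in
$\widehat\C\setminus H$ is bounded by an absolute constant.

{\rm(b)} For every irrational $\ta$, the set $H$ is a full continuum containing
$p$ and $c$, and $P:H\to H$ is a homeomorphism. It is the Hausdorff limit of the
closed Siegel disks of a sequence of bounded type numbers $\ta_k\to\ta$.
\end{theorem}

It follows that $H\cap H'=\{c\}$ and that $H'$ contains no forward image of $c$.
So $P^{-n}(H')$ has $2^n$ components, the \emph{$H'$-pullbacks of order $n$}, and
$P^n$ is univalent near each of them. The point of a pullback which maps to $c$
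is its \emph{root}. A pullback can meet $H$ only at its root, and exactly one
pullback of each order does so.

\begin{theorem}[Dudko--Lim]\label{dlim}
The $H'$-pullbacks whose roots are not in $H$ have uniformly bounded diameters in
the hyperbolic metric of $V$.
\end{theorem}

For bounded type this is \cite[Theorem A(3)]{DLim}, with an absolute constant.
The general case follows from Theorem~\ref{dl}(b). Indeed, such a pullback is the
Hausdorff limit of pullbacks for $\ta_k$, whose roots lie off the closed Siegel
disks for large $k$, and the Riemann maps of the complements of these disks
converge to that of $\widehat\C\setminus H$.

\begin{theorem}[Dudko--Lyubich]\label{star}
If $p$ is a Cremer point, then $H$ is star-like. That is, there is a set of
angles $Q\subsetneq\R/\Z$, invariant under the rotation by $\ta$, such that
$H=\bigcup_{\phi\in Q}I_\phi$ and $P(I_\phi)=I_{\phi+\ta}$. Here the $I_\phi$ are
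arcs, disjoint away from $p$, which emanate from $p$ in the cyclic order of their
angles.
\end{theorem}

This is property (VI) in \cite[\S1.2]{DL1}, whose proof belongs to the companion
paper \cite{DL2}. We have made explicit that the index $\phi$ is an angle, and so
records the cyclic order. For $\ta$ of high type we can use \cite{Che} instead;
see the remark after Lemma~\ref{hairs}.

\subsection{The external map}

If $\Phi$ is a Riemann map from $\{|z|>1\}$ onto $V$, then
$f(w)=\Phi(e^{2\pi i\bar w})$ is an anticonformal universal covering $\HH\to V$
with period $1$. The cluster set $E_x$ of $f$ at $x\in\R$ is the impression of a
prime end of $\widehat\C\setminus H$.

\begin{lemma}\label{ext}
For a suitable $\Phi$ there are a univalent map $\Psi:\HH\to\HH$ and an increasing
homeomorphism $h$ of $\R$, with $h(0)=0$ and $h(s+1)=h(s)+1$, which have the
following properties. Put $g(x)=h(h^{-1}(x)+\ta)$ and $v=g(0)$, and call the
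intervals $h([s,s+|\e_m|])$ intervals of level $m$.
\begin{enumerate}
\item $P\circ f\circ\Psi=f$, $\Psi(w+2)=\Psi(w)+1$, and
$\Psi(\HH)=\HH\setminus f^{-1}(H')$.
\item $\Psi$ is real on $(v,v+1)$ and equals $g^{-1}$ there.
\item Intersecting intervals of the same level have comparable lengths.
\end{enumerate}
\end{lemma}

Let $\ell_m(x)$ be the length of the interval of level $m$ with left endpoint
$x$. Since $|\e_m|>2|\e_{m+2}|$, property (3) gives a constant $\mu<1$ with
\begin{equation}\label{decay}
\ell_{m+2}(x)\le\mu\,\ell_m(x).
\end{equation}

\begin{proof}
For bounded type, normalize $f$ by $f(0)=c$ and let $g$ be the lift of
$P|_{\partial H}$. As $P:V\setminus H'\to V$ is a double covering, its inverse
has a lift $\Psi$ satisfying (1) and (2). Apply this to the numbers $\ta_k$ of
Theorem~\ref{dl}(b) to get $f_k,h_k,g_k,\Psi_k$.

Lengths in $\R/\Z$ are harmonic measures from infinity. Removing the preimage of
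the Siegel disk can only decrease the harmonic measure of an arc, and after this
removal the polynomial doubles it. Hence $|g_k^{-1}(U)|\ge|U|/2$ for every arc
$U$. Given a small $\e>0$, some arc $h_k([s,s+\e/2])$ has length at least $\e/4$.
For large $k$, any arc $h_k([s',s'+\e])$ contains one of its first $n$
preimages, where $n$ depends only on $\e$ and $\ta$. So the maps $h_k^{-1}$ are
equicontinuous.

In particular, if $3|\e_m|<1/2$, then the total length of three consecutive
intervals of level $m$ is bounded away from $1$. Theorem~\ref{dl}(a) bounds the
cross-ratio of their four endpoints, and shows that the middle interval is at
most a constant times as long as either neighbor. This gives (3) and
\eqref{decay} uniformly in $k$, so the maps $h_k$ are equicontinuous too.

Along a subsequence, $h_k$ converges to a homeomorphism $h$, and $f_k\to f$ by
the Carath\'eodory kernel theorem. The reflected maps $\Psi_k$ converge to a
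univalent map $\Psi$. Properties (2), (3) and the identities in (1) pass to the
limit. These identities show that $f\circ\Psi$ is a covering of the connected set
$V\setminus H'$ and that $\Psi(\HH)$ is invariant under integer translations,
which gives the rest of (1).
\end{proof}

Put $c_i=g^i(0)$ for $i\in\Z$, so that $c_1=v$. The points of $c_{-k}+\Z$,
$k\ge0$, are called \emph{precritical}. Let $G=\Psi^{-1}$. Its boundary value at
a non-integer $x$ is $g(x)+\lfloor x\rfloor$. Denote the left and right limits
of this increasing function by $G_-(x)$ and $G_+(x)$; thus $G_-(0)=v-1$ and
$G_+(0)=v$. Define
\[
\tau_\pm(x)=\lim_{n\to\infty}2^{-n}G_\pm^n(x),\qquad
O(x)=(\tau_-(x),\tau_+(x)).
\]
The limits are uniform, $\tau_\pm(x+1)=\tau_\pm(x)+1$, and
$\tau_\pm\circ G_\pm=2\tau_\pm$. If $x$ is not precritical, the two values
coincide and we write $\tau(x)$. The interval $O(c_{-k})$ has length $2^{-k-1}$
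and, modulo $1$, is mapped by $\si^k$ onto the half-circle $O(0)$. Precritical
points are dense, so $\tau_+(x)<\tau_-(x')$ for $x<x'$.

Thus the values of $\tau_\pm$ form, modulo $1$, a minimal Cantor set contained in
a half-circle, on which $\si$ has rotation number $\ta$. This is the set $F$, and
the intervals $O(c_{-k})$ are its \emph{holes}. For an interval $U$ with
endpoints $x<x'$ put $A(U)=(\tau_+(x),\tau_-(x'))$.

Lifting the B\"ottcher parametrization of the basin of infinity by $f$, we get a
holomorphic map $b:\HH\to\HH$ such that $f(b(\zeta))$ has external angle
$\re\zeta$ and potential $2\pi\im\zeta$. After adding an integer to $b$,
\[
b(\zeta+1)=b(\zeta)+1,\qquad b(\zeta)=\Psi(b(2\zeta)).
\]
Let $X(t)\subset\HH\cup\R$ be the cluster set of $b$ at $t\in\R$. A
\emph{neighborhood} of $t$ will mean a half-disk centered at $t$.

\begin{lemma}\label{cont}
The functions $\Psi(w)-w/2$ and $b(\zeta)-\zeta$ are bounded. If
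$\Psi(w_n)\to x\in\R$, then $w_n$ accumulates only in $[G_-(x),G_+(x)]$. If
$b(\zeta_n)\to x\in\R$, then $\zeta_n$ accumulates only in
$[\tau_-(x),\tau_+(x)]$.
\end{lemma}

\begin{proof}
For non-integers $x'<x''$, the map $\Psi$ sends the semicircle over
$(G(x'),G(x''))$ to a crosscut of $\HH$ from $x'$ to $x''$. It sends the inner
side to the inner side and the outer side to the outer side. So $\Psi$ is bounded
on bounded sets. The function $\Psi(w)-w/2$ is periodic and has a limit at
$i\infty$, so it is bounded. Letting $x'\uparrow x$ and $x''\downarrow x$ gives
the claim about $w_n$, because $w_n$ cannot accumulate inside $\HH$.

The function $b(\zeta)-\zeta$ is bounded for $\im\zeta\ge1$, and hence everywhere
by the functional equation. Finally, $b(2^k\zeta_n)=G^k(b(\zeta_n))$ accumulates
only in $[G_-^k(x),G_+^k(x)]$. Divide by $2^k$ and let $k\to\infty$.
\end{proof}

Each component $Y=(v+k,v+k+1)$ of $\R\setminus(v+\Z)$ defines a \emph{branch}
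\[
\Psi_Y(w)=\Psi(w-k)+k,\qquad\text{with}\quad \Psi_Y(b(\zeta))=b((\zeta+k)/2).
\]
It is real on $Y$ and equals $g^{-1}$ there. The corresponding map of angles
$t\mapsto(t+k)/2$ sends $O(x)$ onto $O(g^{-1}(x))$ for $x\in Y$, and $A(U)$ onto
$A(g^{-1}(U))$ for $U\subset Y$.

For $x\notin\{c_1,\dots,c_n\}+\Z$ let $\chi_{x,n}$ be the composition of $n$
branches which agrees with $g^{-n}$ near $x$. It is real on the component of
$\R\setminus(\{c_1,\dots,c_n\}+\Z)$ containing $x$. Let $S=\{is:0<s\le1\}$. The
\emph{spike} at the precritical point $y=c_{-k}+j$ is the curve
$S(y)=\chi_{0,k}(S)+j$, which ends at $y$.

The curve $\Gamma=\Psi(v+\frac12+i\R_+)$ avoids $f^{-1}(H')$, so
$H'\setminus\{c\}$ lifts homeomorphically to the region between $\Gamma-1$ and
$\Gamma$. Fix a component $B$ of this lift. Every component of
$H'\setminus\{c\}$ accumulates at $c$, and $\Psi(\HH)$ contains a neighborhood of
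every non-integer point. Hence $B$ accumulates on $\R$ exactly at $0$.

\subsection{Real bounds}

Put $K_m=h((0,-\e_m))$. This interval contains no point of $c_i+\Z$ with
$0<i<q_{m+1}$. The next lemma is the analog of the Herman--\'Swi\c atek bounds
for critical circle maps. Such bounds for the external map also appear in
\cite{DLim}; we derive the form which we need.

\begin{lemma}\label{real}
We have $\ell_{m+1}(0)\asymp\ell_m(0)$, $\ell_{m+1}(v)\asymp\ell_m(v)$ and
$(g^{-q_m})'(0)\gtrsim1$. The distortion of $g^{1-q_{m+1}}$ on $K_m$ is bounded.
\end{lemma}

\begin{proof}
We first show that for small $r_1<r_2$
\begin{equation}\label{ahl}
\frac{g(r_2)-v}{g(r_1)-v}\cdot\frac{v-g(-r_2)}{v-g(-r_1)}
\gtrsim\Bigl(\frac{r_2}{r_1}\Bigr)^4.
\end{equation}
A small semicircle $|w|=r$ meets $B$. So it contains two disjoint arcs in
$\Psi(\HH)$ which join $\pm r$ to $f^{-1}(H')$. Their angular sizes satisfy
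$\vartheta_++\vartheta_-\le\pi$. For $r_1<r<r_2$ these arcs form two families, of
extremal widths $\int dr/(r\vartheta_\pm)$, and the sum of the widths is at least
$\frac4\pi\log(r_2/r_1)$. The $G$-image of the first family joins
$[g(r_1),g(r_2)]$ to $\R\setminus(v,v+1)$, so its width is at most
$\frac1\pi\log\frac{g(r_2)-v}{g(r_1)-v}+O(1)$. The second family is treated in
the same way, and \eqref{ahl} follows.

We may assume that $m$ is large. Put $\ell=\ell_m(0)$. Near $0$ we have
$g=\chi\circ\gamma$, where $\gamma=g^{q_{m+1}}-d_{m+1}$ and
$\chi=\chi_{0,q_{m+1}-1}+d_{m+1}$. The map $\chi$ is real on
$W=h((\e_m,\e_{m+1}-\e_m))$, so it has bounded distortion on a disk of radius
$\asymp\ell$ about $0$. Let $r_1$ be the greater length of the two intervals of
level $m+1$ at $0$, and let $r_2$ be a small fixed multiple of $\ell$. Suppose
that $r_1<r_2$. By Lemma~\ref{ext}(3), $|\gamma(\pm r_2)|\lesssim r_2$ and
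$|\gamma(\pm r_1)-\gamma(0)|\gtrsim r_1$. So the left side of \eqref{ahl} is
$\lesssim(r_2/r_1)^2$, and $r_2\lesssim r_1$. This proves
$\ell_{m+1}(0)\asymp\ell$.

The map $\kappa=\chi_{0,q_m}+d_m$ is real on $h((-\e_m,\e_m))$, and $\kappa(0)$ is
an endpoint of $K_m$. Take $x\in K_m$ at distance $\e\ell$ from $\kappa(0)$. The
points $x$ and $\kappa(x)$ bound an interval of level $m$, so by the Koebe theorem
\[
\ell\lesssim|x-\kappa(x)|\le\e\ell+C(\e)\kappa'(0)\ell.
\]
Fixing a small $\e$, we get $\kappa'(0)\gtrsim1$.

One component of $W\setminus\ol{K_m}$ is of level $m$. The other is
$\kappa(h((0,\e_{m+1})))$, which by the above has length $\gtrsim\ell$. Hence
$\chi$ has bounded distortion on $K_m$. It maps $K_m$ and $h((0,\e_{m+1}))$ to
intervals of levels $m$ and $m+1$ whose closures contain $v$. Therefore
$\ell_{m+1}(v)\asymp\ell_m(v)$.
\end{proof}

\begin{lemma}\label{cone}
There is $R$ such that:
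\begin{enumerate}
\item $\Psi(\Da((v-1,v)))\subset N_R(S)$ and $S\subset N_R(B)$;
\item the curve $f(S)$ lands at $c$;
\item for every precritical $y\in(v-1,v)$, the set $\Psi(S(y))$ has
$\rho$-diameter at most $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x>0$ be small, and choose $m$ with $h(|\e_{m+1}|)\le x\le h(|\e_m|)$. The
interval $[h(\ta+|\e_{m+2}|),h(\ta+|\e_m|)]$ contains $g(x)$. By \eqref{decay}
and Lemma~\ref{real}, its length and its distance to $v$ are $\asymp\ell_m(v)$,
and its $\Psi$-image has length $\asymp\ell_m(0)\asymp x$. By the Koebe theorems,
$\Psi(\Da((v,v+1)))$ contains a half-disk of radius $\asymp x$ about $x$. In the
same way $\Psi(\Da((v-2,v-1)))$ contains one about $-x$.

The sets $B$ and $\Psi(\Da((v-1,v)))$ avoid these half-disks. They are bounded and
accumulate on $\R$ only at $0$ (Lemma~\ref{cont}). So both lie within bounded
distance of $S$. Since $B$ is connected and accumulates at $0$, also $S$ lies
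within bounded distance of $B$. This proves (1). Now (2) follows, because
$f(w)\to c$ as $w\to0$ in $B$.

Let $y=c_{-k}+j$ and $B_y=\chi_{0,k}(B)+j$. The connected sets $f(\Psi(B_y))$ and
$f(\Psi(B_y+1))$ are exchanged by $\psi$, so they lie in different $H'$-pullbacks
of order $k+1$. The second accumulates on $H$, since $y+1\in(v,v+1)$. So
Theorem~\ref{dlim} applies to the first, and $\Psi(B_y)$ is covered by the integer
translates of a $\rho$-ball of bounded radius. If the translates are disjoint,
then $\Psi(B_y)$ lies in one of them. Otherwise its height is bounded below, while
its Euclidean diameter is bounded by Lemma~\ref{cont}. In both cases its
$\rho$-diameter is bounded, and (3) follows from (1).
\end{proof}

By translation, (1) and (3) describe the action of any branch $\Psi_Y$ over the
adjacent intervals $Y\pm1$. If $e$ is the common endpoint of $Y$ and $Y\pm1$, then
the role of $S$ is played by the spike at the integer $g^{-1}(e)$.

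\section{Main theorem}

A single branch can be almost an isometry at points close to $\R$. We begin by
showing that a definite contraction occurs within a bounded number of levels,
however large the partial quotients of $\ta$ are.

\begin{lemma}\label{contr}
For every $\e>0$ there are $L$ and $\lambda<1$ with the following property. If
$x\in\R\setminus(\{c_1,c_2,\dots\}+\Z)$, $w\in\HH$,
$\e\ell_m(x)\le|w-x|\le1/4$ and $n\ge q_{m+L}$, then
$\|\chi_{x,n}'(w)\|\le\lambda$.
\end{lemma}

\begin{proof}
Put $x_i=g^{-i}(x)$ and $w_i=\chi_{x,i}(w)$, and let $Y_i$ be the component of
$\R\setminus(v+\Z)$ containing $x_i$. By Lemma~\ref{cont}, $|w_i-x_i|$ is bounded.
Say that $w$ is \emph{caught} at time $i$ if $w_i$ lies within distance $R$ of
$\Da(Y_i-1)\cup\Da(Y_i+1)$. By Lemma~\ref{cone}(1), $w_{i+1}$ is then within
bounded distance of $\HH\setminus\Psi(\HH)$, so
$\|\Psi'_{Y_i}(w_i)\|\le\lambda(R)<1$. It suffices to find $R$ and $L$ such that
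$w$ is always caught before time $q_{m+L}$.

Let $y=\re w$ and $\eta=\im w$. We may assume that $\eta$ is small, since
otherwise $w$ is caught at time $0$. Let $\hat I_j$ be the union of four
consecutive intervals of level $j$, two on each side of $y$. Take the largest
$j\le m+L-4$ with $|\hat I_j|>\eta$, and put $U=(y-\eta,y+\eta)\cap\hat I_j$. The
parts of $U$ on the two sides of $y$ have lengths $\asymp\eta$. Let $U'$ be the
smallest interval containing $U$ and $x$. Its length is less than $1$. Put
$q=q_{j+1}$.

\emph{Case 1: $U'$ contains a point $e\in c_i+\Z$ with $1\le i\le q$.} Take the
least such $i$. Then $\chi=\chi_{x,i-1}$ is real on $U'$, and $\chi(e)$ is an
endpoint of $Y_{i-1}$. If $e\notin U$, put $U''=U$. If $e\in U$, let $U''$ be the
open interval of level $j$ adjacent to $e$ on the side away from $x$. It has
length $\gtrsim\eta$, and $\chi$ is real on it because $|\delta(r)|\ge|\e_j|$ for
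$0<r<q$. In both cases $w$ is within bounded distance of $\Da(U'')$, and
$\chi(U'')\subset Y_{i-1}\pm1$. So $w$ is caught at time $i-1$.

\emph{Case 2: there is no such point.} Then $|h^{-1}(U')|<2|\e_j|$, which gives
$|w-x|\lesssim\ell_j(x)$. If $L$ is large, \eqref{decay} forces $j<m+L-4$. Hence
$\hat I_{j+1}\subset\ol U$. Put $d=d_{j+1}$. The map $\chi_{x,q}+d$ is real on $U$
and sends each interval of level $j+1$ at $y$ to an adjacent one. By the Koebe
theorem its derivative at $y$ is $\asymp1$, and therefore
\[
\rho(w_q+d,w_0)\le C
\]
for a constant $C$.

Take $R$ large compared with $C$, and suppose that $w$ is not caught before time
$N=q_{j+2}+2q\le q_{m+L}$. We claim that $\re w_i\in Y_i$ for $i<N$. All these
points $w_i$ are close to $\R$, and $\re w_i\notin\ol{Y_i\pm1}$. This settles
$i=0$. If $\re w_i\in Y_i=(v+k,v+k+1)$, then by Lemma~\ref{cont} the point
$w_{i+1}$ is close to the interval $[k,k+1]$. This interval contains $x_{i+1}$,
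and a small neighborhood of it contains just one point of $v+\Z$. The claim
follows by induction.

Thus the ball of radius $C$ about $w_i$ lies over $Y_i$. So if
$\rho(w_{i+q}+d,w_i)\le C$ and $i+q<N$, then $Y_{i+q}+d=Y_i$. The same branch is
then applied to $w_{i+q}+d$ and to $w_i$, and the inequality holds for $i+1$.
Consequently none of the intervals $[x_i,x_{i+q}+d]$ with $i<q_{j+2}+q_{j+1}$
meets $v+\Z$. But these are $q_{j+2}+q_{j+1}$ consecutive preimages of an interval
of level $j+1$, so they cover the circle. This is a contradiction.
\end{proof}

The next lemma is a version, in our coordinate, of \cite[Theorem A(2)]{DLim}.

\begin{lemma}\label{spike}
There is $R$ such that $S(c_{-k})\subset N_R(\Da(g^{-k}(K_m)))$ whenever
$q_m\le k<q_{m+1}$.
\end{lemma}

\begin{proof}
Put $\kappa=\chi_{0,q_m}$ and $x=\kappa(0)$, and let $s\ge\ell_m(0)$. By
Lemma~\ref{real}, the Koebe one-quarter theorem and univalence,
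$|\kappa(is)-x|\gtrsim\ell_m(0)\asymp\ell_m(x)$. The point $is$ is within distance
$\log(s/\ell_m(0))+O(1)$ of $\Da(K_m)$, and $|\kappa(K_m)|\asymp\ell_m(0)$. Hence
$|\kappa(is)-x|\lesssim s$. Fix $s_0$ so that this last quantity is at most $1/4$
for $s\le s_0$.

For large $m$ let $\Lambda_m$ be the $\rho$-length of
$\chi_{0,q_m}([i\ell_m(0),is_0])$. Lemma~\ref{contr} applies at every point of this
curve, with $n=q_{m+L+1}-q_m\ge q_{m+L}$. Therefore
\[
\Lambda_{m+L+1}\le\lambda\Lambda_m+\log\frac{\ell_m(0)}{\ell_{m+L+1}(0)}.
\]
The last term is bounded, so the sequence $\Lambda_m$ is bounded. It follows that
$\chi_{0,k}([i\ell_m(0),i])$ has bounded length for $k\ge q_m$. The rest of $S$ is
within bounded distance of $\Da(K_m)$, and $\chi_{0,k}$ is real on $K_m$ for
$k<q_{m+1}$.
\end{proof}

Consider the nested intervals
\[
U_m=h((\ta-\e_m,\ta-\e_m-\e_{m-1}))=g^{1-q_m}(K_{m-1})+d_m.
\]
The point $v$ divides $U_m$ into two parts, one of which is $g(K_m)$.

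\begin{lemma}\label{piece}
There is $R$ such that, for all large $m$, every $t\in A(U_m)$ has a neighborhood
whose $b$-image lies in $N_R(\Da(U_m))$.
\end{lemma}

\begin{proof}
Put $\Theta_m=\chi_{x,q_{m+1}}+d_{m+1}$, where $x\in g(K_m)$. This map is real on
$g(K_m)$ and sends it onto $U_{m+1}$. Its first branch sends the half-disk over
the other part of $U_m$ into a bounded neighborhood of $S$, by
Lemma~\ref{cone}(1). Its remaining branches send $S$ into a bounded neighborhood
of $\Da(U_{m+1})$, by Lemma~\ref{spike} with $k=q_{m+1}-1$. Using \eqref{thin} we
obtain a constant $C$ with
\begin{equation}\label{step}
\Theta_m(\Da(U_m))\subset N_C(\Da(U_{m+1})).
\end{equation}

Fix $m_0$ with $|U_{m_0}|<1/8$. Choose an open interval $U$ which contains $v$ and
$h(\ta+\e_{m_0+1})$ and whose closure lies in $U_{m_0}$. Put
\[
T_{m_0}=b(A(U)\times(0,1]),\quad T_{m+1}=\Theta_m(T_m),\quad
D_m=\sup_{w\in T_m}\rho(w,\Da(U_m)).
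\]
By Lemma~\ref{cont}, $T_{m_0}$ is bounded and accumulates on $\R$ only in $\ol U$.
So $D_{m_0}$ is finite, and $D_{m+1}\le D_m+C$ by \eqref{step}.

Each $T_m$ is the $b$-image of a rectangle based on an interval $A_m$, and the
diameters of these rectangles tend to $0$. The choice of $U$ gives
$A_{m_0+1}\supset A(g(K_{m_0+1}))$. By induction $A_m\supset A(U_m)\ni\tau(v)$ for
$m\ge m_0+2$. It remains to show that $D_m$ is bounded. For large $m$ we have
$T_m\subset T_{m_0}$, so both $T_m$ and $\Da(U_m)$ lie in the hyperbolically convex
set $\Omega=N_{D_{m_0}}(\Da(U_{m_0}))$.

Up to an integer translation, the composition
$\Theta=\Theta_{m+L-1}\circ\dots\circ\Theta_m$ equals $\chi_{x,n}$ with
$n\ge q_{m+L}$ and $x\in h((\ta,\ta+\e_{m+1}))$. To see this, take
$s_{m+L}\in(0,\e_{m+L+1})$ outside $\Z+\ta\Z$ and put $s_j=s_{j+1}+\e_{j+1}$. Then
$s_j\in(0,\e_{j+1})$, so $h(\ta+s_j)\in g(K_j)$, and we may take $x=h(\ta+s_m)$.

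The distance from $x$ to the endpoints of $U_m$ is
$\gtrsim\ell_m(v)\asymp\ell_m(x)$, with a constant independent of $L$. Indeed,
$U_m$ contains an interval of level $m+1$ beyond $v$. The part of $U_m$ beyond
$h(\ta+\e_{m+1})$ contains the image of $h((0,\e_{m+2}))\subset K_{m-1}$ under
$g^{1-q_m}+d_m$. Both are comparable with $U_m$ by Lemma~\ref{real}.

So for suitable $L$ and $\lambda<1$, Lemma~\ref{contr} gives
$\|\Theta'\|\le\lambda$ at the points of $\Omega\setminus\Da(U_m)$ within Euclidean
distance $1/4$ of $x$. The other points of $\Omega$ lie in a fixed compact subset
of $\HH$, where the first branch already contracts uniformly. Increasing $\lambda$,
we may apply this estimate along the shortest geodesic from any point of $T_m$ to
$\Da(U_m)$. Together with \eqref{step} this gives $D_{m+L}\le\lambda D_m+LC$.
\end{proof}

A \emph{cell of level $m$} is an integer translate of an interval $g^{-j}(K_m)$
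with $0\le j<q_{m+1}$. The cells of levels $m$ and $m+1$ are the intervals into
which $\R$ is cut by the points of $c_{-j}+\Z$, $0\le j<q_m+q_{m+1}$.

\begin{lemma}\label{cell}
There is $R$ such that for every cell $U=g^{-j}(K_m)$ of large level, every
$t\in A(U)$ has a neighborhood whose $b$-image lies in
$N_R(\Da(U)\cup S(c_{-j}))$. If $x$ is not precritical, then $X(\tau(x))=\{x\}$, and
hence $\imp(\tau(x))\subset E_x$.
\end{lemma}

\begin{proof}
For $j=0$, start from Lemma~\ref{piece}, apply the branch which is real on
$g(K_m)$, and use \eqref{thin} and Lemma~\ref{cone}(1). For other $j$ apply
$\chi_{0,j}$, which is real on $K_m$.

A point $x$ which is not precritical lies in cells of arbitrarily large level.
They shrink to $x$, so their indices $j$ tend to infinity. By Lemma~\ref{spike} the
corresponding sets $N_R(\Da(U)\cup S(c_{-j}))$ also shrink to $x$, modulo $1$.
\end{proof}

We turn to non-exceptional angles. Let $U$ be a closed interval of length less
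than $1$ with precritical endpoints; we allow $U$ to be a single point. Say that
$t\in\R$ is \emph{$R$-controlled by $U$} if some neighborhood of $t$ has its
$b$-image within distance $R$ of the union of $\Da(U)$, the spikes at the endpoints
of $U$, and at most $R$ points of $\HH$.

Suppose that this is so, and that a branch $\Psi_Y$ sends the angle $t$ to $t'$. By
\eqref{thin} and Lemma~\ref{cone} there is a constant $C$ for which the following
rules hold.
\begin{enumerate}
\item[(i)] If $U\subset Y$, then $t'$ is $R$-controlled by $g^{-1}(U)$.
\item[(ii)] If $U$ contains an endpoint of $Y$, then $t'$ is $(R+C)$-controlled by
$g^{-1}(U\cap\ol Y)$. We call such a step a \emph{cut}.
\item[(iii)] If $U\subset Y\pm1$, then $t'$ is $(R+C)$-controlled by the integer
$g^{-1}(e)$, where $e$ is the common endpoint of $Y$ and $Y\pm1$.
\end{enumerate}
In (ii) and (iii), the half-disk over the part of $U$ outside $Y$ is mapped close to
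the spike at the new integer endpoint, and the spikes at endpoints outside $Y$
become sets of bounded diameter. Since every cut costs a constant, we must find
stretches of the orbit on which only a few cuts occur.

\begin{lemma}\label{bounded}
If $t$ is not exceptional, then for infinitely many $n$ the sets $X(2^nt)$ lie in
$\HH$ and have uniformly bounded $\rho$-diameters.
\end{lemma}

\begin{proof}
The orbit of $t$ stays in the holes, so it visits $O(0)$ at infinitely many times
$n_1<n_2<\dots$. Let $t_i\in O(0)$ represent $\si^{n_i}(t)$, and put
$k_i=n_{i+1}-n_i$. Then $2t_i\in O(y_i)$, where $y_i\in(v-1,v)$ is congruent to
$c_{1-k_i}$. To pass from $t_{i+1}$ to $t_i$ one applies $\chi_{0,k_i-1}$, then the
integer translation taking $c_{1-k_i}$ to $y_i$, and then $\Psi$.

It suffices to find $R$ such that infinitely many $t_i$ are $R$-controlled by the
point $0$. Indeed, the passage to $t_{i-1}$ turns $S$ into $\Psi(S(y_{i-1}))$, which
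has bounded diameter by Lemma~\ref{cone}(3). The connected $b$-image of a
neighborhood of $t_{i-1}$ is then covered by a bounded number of balls of bounded
radius. We consider three cases.

\emph{Case 1: $k_i$ does not tend to infinity.} Then $y_i$ takes some value $y$
infinitely often. By Lemma~\ref{cont}, the set $b(O(y)\times(0,1])$ is bounded and
accumulates on $\R$ only at $y$. So it lies within bounded distance of
$\Da((v-1,v))$, and Lemma~\ref{cone}(1) applies.

\emph{Case 2: $k_i\to\infty$, and infinitely many $k_i$ are not records.} For such
a $k_i$ choose $m$ with $q_m+q_{m+1}\le k_i-1<q_{m+1}+q_{m+2}$, and write
\[
k_i-1=j+q_m+lq_{m+1},\qquad 0\le j<q_{m+1}.
\]
Then $l\ge1$ and $q_m+lq_{m+1}\le q_{m+2}$, so $y_i$ lies in a translate $U$ of the
cell $g^{-j}(K_m)$. If $j+1=q_{m+1}$, then $k_i=q_m+(l+1)q_{m+1}$ would be a record.
Hence $j+1<q_{m+1}$, the cell $U$ avoids $v+\Z$, and $\ol U\subset(v-1,v)$. By
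Lemma~\ref{cell} the angle $2t_i$ is controlled by $\ol U$, and rule (iii) applies.

\emph{Case 3: $k_i\to\infty$, and $k_i$ is a record for all large $i$.} We first
describe the passage from $t_{i+1}$ to $t_i$ when $t_{i+1}$ is controlled by a small
interval $h([0,u])$. Rules (i)--(iii) give the following procedure.
\begin{itemize}
\item For $r=1,\dots,k_i-1$ in turn: if $\delta(r)\in(0,u)$, there is a cut and $u$
is replaced by $\delta(r)$.
\item If then $\delta(k_i)\notin(0,u)$, the angle $t_i$ is controlled by the point
$0$. Otherwise there is one more cut, and $t_i$ is controlled by
$h([0,u-\delta(k_i)])$.
\end{itemize}
Cuts occur only at records $r\le k_i$ for which $\delta(r)$ lies in the original
interval $(0,u)$.

Next, every $t_i$ with large $i$ is controlled, with a uniform constant, by an
interval $h([0,u_i])$ which we now specify. The record $k_i$ has one of the two forms
below. In both, $y_i\in U_m+\Z$, so we can use Lemma~\ref{piece} and rule (ii).
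\begin{itemize}
\item[(A)] $k_i=q_{m-1}+lq_m\le q_{m+1}$ with $l\ge2$. Then $u_i=-\e_m$, and there is
no $r<k_i$ with $\delta(r)\in(0,u_i)$.
\item[(B)] $k_i=q_m+q_{m+1}$. Then $u_i=-\e_m-\e_{m-1}$. This number has the sign of
$\e_m$ and $|u_i|<|\e_{m-1}|$. So the only possible record $r<k_i$ with
$\delta(r)\in(0,u_i)$ is $r=q_m$.
\end{itemize}

Call $i$ \emph{minimal} if $k_i<k_j$ for all $j>i$. There are infinitely many minimal
indices. For a large minimal $i$, run the procedure starting from $u_{i+1}$. It shows,
after at most one cut, that $t_i$ is controlled by $0$, unless
\begin{equation}\label{bad}
k_i=q_m\quad\text{and}\quad k_{i+1}=q_m+q_{m+1}\quad\text{for some }m.
\end{equation}
So we may assume that \eqref{bad} holds for all large minimal indices. Fix one of
them, $i$. The number $\min_{j>i}k_j$ is attained at a minimal index, so it is a
denominator greater than $q_m$. Hence $k_{i+2}\ge q_{m+1}$.

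Now pass from $t_{i+2}$ to $t_{i+1}$, starting from $u_{i+2}$. There is at most one
cut with $r<k_{i+2}$. The only records in $[q_{m+1},k_{i+1}]$ are the two endpoints.
So there are at most three cuts in all. If the result is that $t_{i+1}$ is controlled
by $0$, we are done. Otherwise, before the last step, $u$ has the sign of
$\delta(k_{i+1})=\e_m+\e_{m+1}$, and $|u|\le|\e_m|$ because the step $r=q_m$ has been
passed. Thus $t_{i+1}$ is controlled by $h([0,u'])$ with $|u'|\le|\e_{m+1}|$. No
$\delta(r)$ with $r\le k_i=q_m$ lies in $(0,u')$. So one more passage, with no cuts,
shows that $t_i$ is controlled by $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
An exceptional angle eventually maps to an angle $\tau(x)$ with $x$ not precritical.
So (2) follows from Lemma~\ref{cell}.

Let $t$ be non-exceptional, and let $n$ run through the times given by
Lemma~\ref{bounded}. Then $X(t)=\Psi^n(X(2^nt))\subset\Psi^n(\HH)$. Since
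$f(\Psi^n(\HH))=\C\setminus P^{-n}(H)$, the impression $\imp(t)=f(X(t))$ avoids
$H_\infty$. For $w\in X(t)$ the Koebe theorems give
\[
\diam X(t)\le C\dist(w,\partial\Psi^n(\HH)),
\]
with $C$ independent of $n$. The right side tends to $0$, because $f(w)\in J$ and the
preimages of $c$ are dense in $J$. So $\imp(t)$ is a point of $J\setminus H_\infty$.

Conversely, let $z=f(w)\in J\setminus H_\infty$. All iterates of $G$ are defined and
continuous near $w$. If $b(\zeta_j)\to w$, then $b(2^n\zeta_j)\to G^n(w)$ for each
$n$. As $b(\zeta)-\zeta$ is bounded, $\re\zeta_j\to\lim_n2^{-n}\re G^n(w)$. So $z$
lies in the impression of exactly one angle $t$. By (2), this angle is not
exceptional.

Finally, the union of the impressions of the angles in $[t-\e,t+\e]$ is a continuum,
and it shrinks to $z$ as $\e\to0$. It is a neighborhood of $z$ in $J$, because the
impressions of the angles outside $(t-\e,t+\e)$ form a compact set which misses $z$.
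Hence $J$ is connected im kleinen at $z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{siegel}]
The necessity of the condition is classical, see \cite[\S18]{Mil}. If the condition
holds, then the critical orbit is dense in the boundary of the Siegel disk, so $H$ is
a closed Jordan disk and every $E_x$ is a point. By Theorem~\ref{main} all impressions
of external rays are degenerate, so $J$ is locally connected. For $\ta$ of
sufficiently high type, the condition is equivalent to the Herman condition by
\cite{Che,SY}.
\end{proof}

From now on $p$ is a Cremer point.

\begin{lemma}\label{hairs}
Every $E_x$ is contained in an arc with endpoint $p$, and $E_x=\{p\}$ for some $x$
which is not precritical.
\end{lemma}

\begin{proof}
Shift the angles in Theorem~\ref{star} so that $c\in I_0$, and put $I_\phi=\{p\}$ for
$\phi\notin Q$. Let $z_k\in I_{-k\ta}$ be the $k$-th preimage of $c$ in $H$. By
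Lemma~\ref{cone}(2) the curve $f(S(c_{-k}))$ lands at $z_k$. By Lindel\"of's theorem
so does the $f$-image of the vertical line over $c_{-k}$. Together with the subarc of
$I_{-k\ta}$ from $p$ to $z_k$, this image forms a curve $\gamma_k$ from $p$ to
infinity. These curves meet only at $p$.

Two curves $\gamma_k$ and $\gamma_l$ cut the plane into two sectors, which correspond
to the two arcs $W$ into which $-k\ta$ and $-l\ta$ cut the circle. The sector of $W$
contains the $f$-image of the vertical strip over $h(W)$. It therefore contains
$I_{-j\ta}\setminus\{p\}$ whenever $-j\ta\in W$. By the cyclic order of the arcs, its
closure meets $H$ only in the arcs $I_\phi$ with $\phi\in\ol W$. Shrinking $W$ to a
point $s$, we get $E_{h(s)}\subset I_s$. For $s\notin Q$ the point $h(s)$ is not
precritical and $E_{h(s)}=\{p\}$.
\end{proof}

For $\ta$ of high type the lemma also follows from \cite{Che}, where $H$ is shown to be
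a Cantor bouquet. A homeomorphism of the plane then takes $H$ to a compact union of
radial segments issuing from $p$, with a dense set of directions in which the segment
is trivial. The radii in these directions confine each impression to one segment, and
each of them defines a prime end with impression $\{p\}$.

\begin{proof}[Proof of Theorem~\ref{cremer}]
By Theorems~\ref{main} and~\ref{old}, the set $J$ is solar.

(1) The set of angles whose impressions contain $p$ is non-empty, closed and forward
invariant. By Theorem~\ref{main} it consists of exceptional angles. So it meets the
minimal set $F$, and hence contains $F$. If $\si^n(t)\in F$, then $t$ is a limit of
other angles of $\si^{-n}(F)$. The impression of each of them meets the finite set
$P^{-n}(p)$. By upper semicontinuity some of them meet $\imp(t)$, so $t$ is not
K-separate. The converse is part of Theorem~\ref{main}.

(2) All angles of $F$ other than the endpoints of holes have the form $\tau(x)$ with
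$x$ not precritical. For them $p\in\imp(\tau(x))\subset E_x$, and Lemma~\ref{hairs}
gives the first claim. It also shows that the set
$F_0=\{t\in F:\imp(t)=\{p\}\}$ is non-empty. This set is forward invariant, hence dense
in $F$, and it is a $G_\delta$-set by upper semicontinuity. So uncountably many rays
land at $p$, and therefore at each of its preimages. By \cite{SZ} there are no other
biaccessible points.

(3) It remains to show that $J$ is not connected im kleinen at a point
$z\in H_\infty$. The map $P|_J$ is open, so it preserves this property, and we may
replace $z$ by an iterate. Thus we may assume that $z\in\imp(t)$, where $t=\tau(x)$
and $x$ is not precritical.

Suppose that $z\ne p$, and let $C$ be a connected neighborhood of $z$ in $J$ which
misses $p$. Angles $t',t''\in F_0$ can be chosen on either side of $t$ and arbitrarily
close to it. Their rays, together with $p$, bound a sector containing $C$. It follows
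that $C\subset\imp(t)\subset H$. But some iterate of $C$ covers $J$, whereas $H$ is an
invariant proper subset of $J$. This is a contradiction.

Suppose that $z=p$, and let $C$ be a connected neighborhood of $p$ in $J$. By Yoccoz's
theorem on small cycles \cite{Yoc}, $C$ contains a repelling periodic orbit. There are
no periodic angles in $F$, so some ray landing on this orbit has its angle $s$ in
$O(0)$. The set $F_0+1/2$ accumulates at both endpoints of $O(0)$ from inside. So two
rays landing at $\psi(p)$, with angles in $O(0)$ on either side of $s$, separate $p$
from a point of $C$. Hence $\psi(p)\in C$, and $C$ cannot be small.
\end{proof}

\end{document}
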